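\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}


\begin{document}
\title{Mesoscopic multiplicative chaos on the critical line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $0<\gamma<1$, we show that the measure $|\zeta(1/2+\ii t)|^{2\gamma}\dd t$, magnified around one of its typical points, converges to Gaussian multiplicative chaos at almost all mesoscopic scales. This establishes a size-biased, mesoscopic form of conjectures by Fyodorov--Keating and Saksman--Webb in the whole subcritical phase.

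The same limit describes the high points of $\zeta$. As a consequence, some ratios of short fractional moments follow explicit beta laws.
\end{abstract}

\maketitle

\begin{rem}
No unproved hypothesis is used. Throughout, $0<\gamma<1$ is fixed, $T\to\infty$, $L=\log\log T$, and $\lambda$ is the uniform probability measure on $[T,2T]$. The letter $p$ denotes a prime.
\end{rem}

\section{Introduction}

\subsection{Main result}

Fyodorov and Keating \cite{FK} predicted that, on bounded and mesoscopic intervals, the large values of $\zeta$ are those of the exponential of a logarithmically correlated Gaussian field. Saksman and Webb \cite{SW} conjectured more precisely that, if $\tau$ has law $\lambda$, the random measure
\begin{equation}\label{eqn:SW}
(\log T)^{-\gamma^2}\left|\zeta\left(\tfrac12+\ii\tau+\ii h\right)\right|^{2\gamma}\dd h
\end{equation}
converges in law to a multiplicative chaos.

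The evidence is of two kinds. First, such convergence is known for random Euler products \cite{SW,AHK}, and Ouimet \cite{Ouimet} recently obtained limit laws for the extremes of $\zeta$ near the critical line.

Second, on the line itself, orders of magnitude are known. The mean of (\ref{eqn:SW}) is bounded above and below \cite{HRS,HS}. Arguin, Ouimet and Radziwi\l\l\ \cite{AOR} proved that, for fixed $0\leq\theta<1$ and with probability tending to $1$,
\begin{equation}\label{eqn:AOR}
\int_{|h|\leq(\log T)^{-\theta}}\left|\zeta\left(\tfrac12+\ii\tau+\ii h\right)\right|^{2\gamma}\dd h=(\log T)^{\gamma^2(1-\theta)-\theta+o(1)}.
\end{equation}
For the critical exponent $\gamma=1$, where mean square formulas apply, Harper, Saksman and Webb have announced convergence to critical chaos. For $\gamma<1$ we know of no limit law for this measure in the literature, at any scale. Even the asymptotics of its mean are unknown, as they involve the zeros at the scale $1/\log T$.

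We identify the limit without any knowledge of that scale, by choosing a short window with probability proportional to its mass. Let $\mu$ be a probability measure on $[T,2T]$, with harmonic extension
$$
u(x,y)=\frac1\pi\int\frac{y\,\mu(\dd t)}{y^2+(t-x)^2}.
$$
Given $\delta>0$, choose $x\in\RR$ with density $u(\cdot,\delta)$. Wrap the line around the unit circle by $\xi(h)=(\ii h-1)/(\ii h+1)$. The \emph{magnification of $\mu$ at scale $\delta$} is the random probability measure $\nu_\delta$ on the circle given by
\begin{equation}\label{eqn:nu}
\int\psi\,\dd\nu_\delta=\frac{1}{\pi u(x,\delta)}\int\psi\left(\xi\left(\frac{t-x}{\delta}\right)\right)\frac{\delta\,\mu(\dd t)}{\delta^2+(t-x)^2}.
\end{equation}
Let $M$ be the Gaussian multiplicative chaos on the circle with parameter $\gamma$, and $|M|$ its total mass (see paragraph \ref{subsection:def}).

\begin{thm}\label{thm:main}
Let $\mu$ be proportional to $|\zeta(1/2+\ii t)|^{2\gamma}\dd t$ on $[T,2T]$, and let $\kappa=0$. For every continuous real function $\Psi$ on the probability measures of the circle,
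\begin{equation}\label{eqn:main}
\int_\kappa^1\left|\E\,\Psi\left(\nu_{(\log T)^{-\theta}}\right)-\E\left(|M|\,\Psi\left(\frac{M}{|M|}\right)\right)\right|\dd\theta\underset{T\to\infty}{\longrightarrow}0.
\end{equation}
\end{thm}

\begin{rem}
This does not prove the convergence of (\ref{eqn:SW}) itself. Our window is size-biased rather than uniform, the measure is divided by its own mass, and the convergence holds in measure in $\theta$ rather than for each $\theta$.
\end{rem}

The limit is exactly solvable, which gives the following illustration.

\begin{cor}\label{cor:beta}
Let $\theta$ be uniform on a fixed subinterval of $(0,1)$, and $\delta=(\log T)^{-\theta}$. The Verblunsky coefficients of $\nu_\delta$ converge jointly in law to independent, rotation invariant variables $(\alpha_j)_{j\geq0}$ with
\begin{equation}\label{eqn:beta}
\PP(|\alpha_j|>r)=(1-r^2)^{(j+1)/\gamma^2-1},\qquad 0\leq r\leq 1.
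\end{equation}
In particular, the probability that
$$
\left|\int_T^{2T}\frac{|\zeta(1/2+\ii t)|^{2\gamma}}{(\delta+\ii(t-x))^2}\,\dd t\right|>r\int_T^{2T}\frac{|\zeta(1/2+\ii t)|^{2\gamma}}{\delta^2+(t-x)^2}\,\dd t
$$
tends to $(1-r^2)^{1/\gamma^2-1}$.
\end{cor}

\subsection{High points and typical intervals}

The predictions in \cite{FK} also concern the set where $|\zeta|$ exceeds a power of $\log T$. We obtain the same limit for this set. Moreover, the size bias can be confined to an arbitrarily small range of exponents: one may first choose a mesoscopic interval uniformly, and only then follow the mass.

\begin{thm}\label{thm:variants}
The convergence (\ref{eqn:main}) holds in both of the following cases.
\begin{enumerate}
\item[(a)] $\kappa=0$ and $\mu$ is uniform on $\{t\in[T,2T]:|\zeta(1/2+\ii t)|\geq(\log T)^\gamma\}$.
\item[(b)] $0\leq\kappa<1$ is fixed, $[T,2T]$ is cut into $\lceil T(\log T)^\kappa\rceil$ equal intervals, and $\mu$ gives them equal masses, being proportional to $|\zeta(1/2+\ii t)|^{2\gamma}\dd t$ on each of them.
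\end{enumerate}
\end{thm}

\subsection{Comparison with random matrices}

Let $Z_n$ be the characteristic polynomial of a Haar distributed unitary matrix of size $n$. The measure $|Z_n(\xi)|^{2\gamma}\dd\xi$, divided by its mean, converges in law to $M$ \cite{Webb,NSW}. The limit in Theorem \ref{thm:main} is therefore also that of the probability measure proportional to $|Z_n|^{2\gamma}$, when the Haar measure is biased by $\int|Z_n|^{2\gamma}$. The matrix counterpart of Theorem \ref{thm:variants}(a) is due to Junnila, Lambert and Webb \cite{JLW}. These works rest on Fisher--Hartwig asymptotics, which have no proven analogue for fractional powers of $\zeta$.

\subsection{Definitions and plan}\label{subsection:def}

The uniform probability measure on the circle is written $\dd\xi$. The probability measures on the circle form a compact space for weak convergence.

\begin{defn}
Let $(N_j)_{j\geq1}$ be independent standard complex Gaussian variables, and $\Phi(w)=\sum_{j\geq1}N_jw^j/\sqrt j$ for $|w|<1$. Then
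$$
M(\dd\xi)=\lim_{r\uparrow1}\,(1-r^2)^{\gamma^2}e^{2\gamma\Re\Phi(r\xi)}\dd\xi .
$$
Against any continuous function, this limit exists in $L^1$, so $\E|M|=1$ \cite{Berestycki,Shamov}.
\end{defn}

Section \ref{sec:chaos} computes the Fisher information of $M$. Section \ref{sec:criterion} gives a general criterion for (\ref{eqn:main}). We show there that the conditional mean of $\nu_\delta$, given the primes at scale $\delta$, is asymptotically the normalized chaos. Any further randomness would strictly increase the Fisher information. However, the sum of this information over all scales is bounded by the entropy of $\mu$, and the chaos already accounts for all of it. Section \ref{sec:zeta} checks the criterion for $\zeta$, for which only exponents are needed.

Distributing an entropy among scales is the principle behind the local entropy averages of Hochman and Shmerkin \cite{HoS} and Tao's entropy decrement argument \cite{Tao}. Recognizing a chaos from the shift of the field at a sampled point follows Shamov \cite{Shamov}. Controlling fractional powers through twisted integer moments comes from \cite{HRS}. Statistics weighted by powers of $|\zeta|$ were studied by Fazzari \cite{Fazzari}.

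\section{The Fisher information of the chaos}\label{sec:chaos}

\subsection{The size-biased law}

Let $\QQ$ be the law of a pair $(\Phi,\xi)$ where $\xi$ is uniform on the circle and
\begin{equation}\label{eqn:rooted}
\Phi(w)=\Phi^0(w)-\gamma\log(1-w\overline\xi),
\end{equation}
with $\Phi^0$ an independent copy of the Gaussian function above. Thus $N_j$ is shifted by $\gamma\overline\xi^j/\sqrt j$. By the Cameron--Martin formula and the $L^1$ convergence, $\QQ(\dd\Phi,\dd\xi)=\PP(\dd\Phi)M(\dd\xi)$. Hence, under $\QQ$, the law of $\Phi$ is $|M|\,\PP$, and the conditional law of $\xi$ given $\Phi$ is $\widehat M=M/|M|$. The limit in (\ref{eqn:main}) is $\E_\QQ\Psi(\widehat M)$.

\begin{thm}[Chhaibi, Najnudel \cite{CN}]
Under $\PP$, the Verblunsky coefficients $(\alpha_j)_{j\geq0}$ of $\widehat M$ are independent and rotation invariant, $\PP(|\alpha_j|>r)=(1-r^2)^{(j+1)/\gamma^2}$, and
$$
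|M|=\prod_{j\geq0}\frac{1-\gamma^2/(j+1)}{1-|\alpha_j|^2}.
$$
\end{thm}

Each factor has mean one, and so does the product. The $\alpha_j$ therefore remain independent under $\QQ$, with the laws (\ref{eqn:beta}). Since Verblunsky coefficients are continuous at measures with infinite support, Corollary \ref{cor:beta} follows from Theorem \ref{thm:main}. As $\overline{\alpha_0}=\int\xi\,\dd\widehat M$, we also get
\begin{equation}\label{eqn:alpha0}
\E_\QQ\left|\E_\QQ(\xi\mid\Phi)\right|^2=\gamma^2.
\end{equation}

\subsection{Change of base point}

For a probability measure $\nu$ on the circle and $|w|<1$, let
\begin{align*}
B_w(\nu)&=\int\frac{1-|w|^2}{|\xi-w|^2}\,\nu(\dd\xi),\\
A_w(\nu)&=(1-|w|^2)\,\partial_{\overline w}B_w(\nu)=\int\frac{\xi-w}{1-\overline w\xi}\,\frac{1-|w|^2}{|\xi-w|^2}\,\nu(\dd\xi),
\end{align*}
and $J_w=|A_w|^2/B_w$. For fixed $w$, these are continuous functions of $\nu$, and $B_w$ is bounded away from $0$. Note that $|A_w|$ is the hyperbolic length of the gradient of $B_w$.

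\begin{lem}\label{lem:J}
For every $|w_0|<1$, $\E_\QQ J_{w_0}(\widehat M)=\gamma^2$.
\end{lem}

\begin{proof}
Let $\phi(w)=(w+w_0)/(1+\overline{w_0}w)$, so that
\begin{equation}\label{eqn:mobius}
1-\phi(w)\overline{\phi(w')}=\frac{(1-|w_0|^2)(1-w\overline{w'})}{(1+\overline{w_0}w)(1+w_0\overline{w'})}.
\end{equation}
The covariance of $\Phi^0$ is $-\log(1-w\overline{w'})$, so $\Phi^0\circ\phi-\Phi^0(w_0)$ has the law of $\Phi^0$. Let $\QQ'$ have density $(1-|w_0|^2)/|\xi-w_0|^2$ with respect to $\QQ$. Under $\QQ'$, the point $\xi'=\phi^{-1}(\xi)$ is uniform and independent of $\Phi^0$. Put
$$
\Phi'(w)=\Phi(\phi(w))-\Phi(w_0)-\gamma\log(1+\overline{w_0}w).
$$
By (\ref{eqn:rooted}) and (\ref{eqn:mobius}), the law of $(\Phi',\xi')$ under $\QQ'$ is $\QQ$. Moreover $\Phi'$ and $\Phi$ determine each other, because $\Phi(0)=0$. So (\ref{eqn:alpha0}) gives $\E_{\QQ'}|\E_{\QQ'}(\xi'\mid\Phi)|^2=\gamma^2$. This is the claim: the conditional expectation equals $A_{w_0}(\widehat M)/B_{w_0}(\widehat M)$, and the law of $\Phi$ under $\QQ'$ has density $B_{w_0}(\widehat M)$ with respect to its law under $\QQ$.
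\end{proof}

\section{A criterion for convergence}\label{sec:criterion}

\subsection{Statement}

Fix $0\leq\kappa<1$, and set
$$
\ell=(1-\kappa)L,\qquad Y=\exp((\log T)^\kappa),\qquad X=T^{1/L^4},
$$
$$
P_0(t)=\sum_{p\leq Y}p^{-1/2-\ii t},\qquad P(t)=\sum_{Y<p\leq X}p^{-1/2-\ii t}.
$$
Then $\sum_{Y<p\leq X}1/p=\ell+O(\log L)$. Let $\cG$ be the set of $t\in[T,2T]$ such that $|P_0(t)|\leq L^2$ and $|P(t)|\leq L^2$.

\begin{prop}\label{prop:criterion}
Let $\mu=\mu_T$ be probability measures with a density with respect to $\lambda$. Suppose that, for every $\epsilon>0$,
\begin{equation}\label{eqn:H}
\mu\left(t\in\cG:\ \frac{\dd\mu}{\dd\lambda}(t)\leq e^{(\gamma^2+\epsilon)\ell},\ \Re P(t)\geq(\gamma-\epsilon)\ell\right)\longrightarrow1.
\end{equation}
Then (\ref{eqn:main}) holds.
\end{prop}

Condition (\ref{eqn:H}) remains true for some $\epsilon=\epsilon_T\to0$. Let $1-\eta$ be the measure of the corresponding set, and let $\mu'$ be $\mu$ conditioned on this set, with associated $u'$ and $\nu'_\delta$. Since $\mu\geq(1-\eta)\mu'$, the two laws of $x$ are at total variation distance at most $\eta$. For a given $x$, the distance between $\nu_\delta$ and $\nu'_\delta$ is at most $1-(1-\eta)u'(x,\delta)/u(x,\delta)$, whose mean is $\eta$. We may thus replace $\mu$ by $\mu'$, and we assume in the rest of this section that
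\begin{equation}\label{eqn:Hstrong}
\mu\leq e^{\gamma^2\ell+o(L)}\lambda,\qquad
\mu\leq e^{2\gamma\Re P-\gamma^2\ell+o(L)}\,\mathbf 1_\cG\,\lambda.
\end{equation}

\subsection{The primes seen from a typical point}

Let $(U_p)$ be independent and uniform on the circle. Under the symbol $\E_U$, each $p^{-\ii t}$ is replaced by $U_p$. Let $Q(t)=\sum_{p\leq X}b_pp^{-1/2-\ii t}$ with $|b_p|\leq A$, where $A$ is fixed. The mean value theorem \cite{MV} gives
\begin{equation}\label{eqn:moments}
\int|Q|^{2j}\dd\lambda\ll\E_U|Q|^{2j}\leq j!\,(2A^2L)^j,\qquad j\leq L^4.
\end{equation}
With $j=\lfloor L^3/6\rfloor$, we get $\lambda(\cG^c)\ll e^{-L^3/6}$.

Put $m=\lceil L^3\rceil$ and $\cE(V)=\sum_{j<2m}V^j/j!$, so that
\begin{equation}\label{eqn:taylor}
|e^V-\cE(V)|\leq e^{|\Re V|}\,|V|^{2m}/(2m)!.
\end{equation}
Suppose that $V=Q_1+\overline{Q_2}$, with $Q_1,Q_2$ as above. By (\ref{eqn:moments}), $V^{2m}/(2m)!$ has $L^8$ norm $O(L/m)^m\leq e^{-2L^3}$, both for $\lambda$ and for the $U_p$. By independence, $\E_Ue^{8|\Re V|}=e^{O(L)}$. Hence
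\begin{equation}\label{eqn:L4}
\left(\E_U|e^V-\cE(V)|^4\right)^{1/4}\ll e^{-L^3}.
\end{equation}

\begin{lem}\label{lem:transfer}
Let $a\in\RR$ be fixed and $V=a\Re P+\ii\Re Q$. Uniformly in $|b_p|\leq A$,
$$
\int_\cG e^V\dd\lambda=\E_Ue^V+O(e^{-L^2}).
$$
\end{lem}

\begin{proof}
On $\cG$ we have $|\Re V|\ll L^2$. By (\ref{eqn:taylor}) and (\ref{eqn:L4}), we may replace $e^V$ by $\cE(V)$ on both sides. By (\ref{eqn:moments}), the $L^2(\lambda)$ norm of $\cE(V)$ is $\ll\sum_jO(L)^{j/2}/\sqrt{j!}=e^{O(L)}$, so the Cauchy--Schwarz inequality allows us to add $\cG^c$ to the domain of integration. Finally, $\cE(V)$ is a linear combination of functions $(n/n')^{\ii t}$ with $n,n'\leq X^{2m}=T^{o(1)}$, and its coefficients have total size $T^{o(1)}$. The terms with $n=n'$ give $\E_U\cE(V)$, and the others contribute $O(T^{-1+o(1)})$.
\end{proof}

For a continuous complex function $f$ with compact support in $(0,\infty)$, define
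$$
W_{\delta,t}(f)=\sum_{Y<p\leq X}f(\delta\log p)\,p^{-1/2-\ii t}.
$$
The next lemma says that, under $\mu$ and at most scales, this is a white noise with drift $\gamma$.

\begin{lem}\label{lem:noise}
Let $g(\delta)=\int e^{\ii\Re W_{\delta,t}(f)}\mu(\dd t)$ and
$$
g_\infty=\exp\left(\ii\gamma\int_0^\infty\Re f(v)\frac{\dd v}{v}-\frac14\int_0^\infty|f(v)|^2\frac{\dd v}{v}\right).
$$
Then $\int_\kappa^1|g(e^{-\theta L})-g_\infty|\,\dd\theta\to0$.
\end{lem}

\begin{proof}
Let $K\geq1$ be such that $f$ is supported in $(e^{-K},e^K)$. Given $s\in[0,2K)$, consider the scales $\delta_k=e^{-s-2Kk}$, for the integers $k$ such that
$$
\kappa L+\sqrt L\leq-\log\delta_k\leq L-\sqrt L.
$$
There are at most $L$ of them, and the sums $W_{\delta_k,t}(f)$ involve disjoint sets of primes. Fix $0<\eta<1/2$, choose $|c_k|=1$ with $c_k(g(\delta_k)-g_\infty)\geq0$, and put
$$
\Pi(t)=\prod_k\left(1+\eta\Re\left(c_ke^{\ii\Re W_{\delta_k,t}(f)}\right)\right).
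$$
This is a linear combination of functions $e^{\ii\Re Q}$, with $|b_p|\leq\|f\|_\infty$ and coefficients of total size at most $2^L$. Lemma \ref{lem:transfer} and independence give
$$
\int_\cG e^{2\gamma\Re P}\,\Pi\,\dd\lambda=\E_U\left(e^{2\gamma\Re P}\right)\prod_k\left(1+\eta\Re(c_kg_k)\right)+O(e^{-L^2/2}),
$$
where $g_k$ is the mean of $e^{\ii\Re W_{\delta_k}(f)}$ when the law of $(U_p)$ is biased by $e^{2\gamma\Re P}$. For bounded $b$ and large $p$,
$$
\log\E_U\exp\left(\frac{2\gamma\Re U_p+\ii\Re(bU_p)}{\sqrt p}\right)=\frac{\gamma^2+\ii\gamma\Re b-|b|^2/4}{p}+O(p^{-3/2}).
$$
By Mertens' theorem, $\E_Ue^{2\gamma\Re P}=e^{\gamma^2\ell+o(L)}$, and $g_k=g_\infty+o(1)$ uniformly in $k$ and $s$. From (\ref{eqn:Hstrong}) we deduce
$$
\log\int\Pi\,\dd\mu\leq\eta\sum_k\Re(c_kg_\infty)+o(L).
$$
On the other hand, Jensen's inequality and $\log(1+r)\geq r-r^2$ for $|r|\leq1/2$ yield
$$
\log\int\Pi\,\dd\mu\geq\eta\sum_k\Re(c_kg(\delta_k))-\eta^2L.
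$$
Thus $\sum_k|g(\delta_k)-g_\infty|\leq\eta L+o(L)$, uniformly in $s$. We integrate over $s$ and let $\eta\to0$. The omitted values of $\theta$ have measure $2/\sqrt L$.
\end{proof}

\subsection{An upper bound on the Fisher information}

We now use the first inequality in (\ref{eqn:Hstrong}).

\begin{lem}\label{lem:fisher}
For every $|w|<1$,
$$
\limsup_{T\to\infty}\frac1{1-\kappa}\int_\kappa^1\E J_w(\nu_{e^{-\theta L}})\,\dd\theta\leq\gamma^2.
$$
\end{lem}

\begin{proof}
Let
$$
H(y)=\int_\RR u\log(Tu)\,\dd x,\qquad F(y)=\int_\RR\frac{|\nabla u|^2}{u}\,\dd x.
$$
We have $|\nabla u|\leq u/y$ and $|\nabla^2u|\ll u/y^2$. Also $u\asymp x^{-2}$ as $|x|\to\infty$, for fixed $T$ and locally uniformly in $y$. Hence $F(y)\leq y^{-2}$, and we may integrate the identity $\Delta(u\log(Tu))=|\nabla u|^2/u$ over $x$ to get $H''=F$.

By (\ref{eqn:Hstrong}), $H\leq\gamma^2\ell+o(L)$ on $(0,\infty)$. Being convex, $H$ is therefore nonincreasing. The relative entropy of $u(\cdot,1)$ with respect to the Cauchy law of center $T$ and scale $T$ is nonnegative, so
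$$
H(1)\geq-\log\pi-\int_\RR u(x,1)\log\left(1+\frac{(x-T)^2}{T^2}\right)\dd x\geq-C
$$
for an absolute constant $C$. For $0<\eta<1$, convexity gives
$$
\int_\eta^1yF(y)\,\dd y=H'(1)-H(1)+H(\eta)-\eta H'(\eta)\leq H(0^+)-H(1).
$$
Consequently, for any fixed $y_0>0$,
\begin{equation}\label{eqn:budget}
\int_0^{y_0}yF(y)\,\dd y\leq\gamma^2\ell+o(L).
\end{equation}

Write $(1+w)/(1-w)=y_0+\ii x_0$. Conformal invariance of harmonic measure gives $B_w(\nu_\delta)=u(x+\delta x_0,\delta y_0)/u(x,\delta)$. The hyperbolic metric is also invariant, so
$$
J_w(\nu_\delta)=\frac{(\delta y_0)^2}{u(x,\delta)}\,\frac{|\nabla u|^2}{u}(x+\delta x_0,\delta y_0).
$$
As $x$ has density $u(\cdot,\delta)$, we obtain $\E J_w(\nu_\delta)=(\delta y_0)^2F(\delta y_0)$. The lemma follows from (\ref{eqn:budget}), after the substitution $y=y_0e^{-\theta L}$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:criterion}}

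Take three independent variables: $\theta$ uniform on $(\kappa,1)$, $\omega$ with law $\mu$, and $h$ standard Cauchy. Put $\delta=e^{-\theta L}$, $x=\omega-\delta h$ and $\xi=\xi(h)$. Then $\xi$ is uniform on the circle and, given $\theta$, the point $x$ has density $u(\cdot,\delta)$. By (\ref{eqn:nu}), $\nu_\delta$ is the conditional law of $\xi$ given $(\theta,x)$.

Let $\varsigma=\varsigma_T(\theta)\in\{-1,1\}$ be the sign of the difference in (\ref{eqn:main}). We must show that
\begin{equation}\label{eqn:goal}
\E\left(\varsigma\left(\Psi(\nu_\delta)-\E_\QQ\Psi(\widehat M)\right)\right)\longrightarrow0.
\end{equation}

We first recover the variables $N_j$ from the primes. With $z=(1+w)/(1-w)$, define $f_j$ by
$$
e^{-vz}-e^{-v}=\sum_{j\geq1}f_j(v)\frac{w^j}{\sqrt j}.
$$
Each $f_j$ is the product of $e^{-v}$ and a real polynomial vanishing at $0$. Frullani's formula gives
\begin{align*}
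\int_0^\infty(e^{-vz}-e^{-v})(e^{-v\overline{z'}}-e^{-v})\frac{\dd v}{v}&=\log\frac{(z+1)(\overline{z'}+1)}{2(z+\overline{z'})}=-\log(1-w\overline{w'}),\\
\int_0^\infty(e^{-vz}-e^{-v})e^{\ii vh}\frac{\dd v}{v}&=\log\frac{1-\ii h}{z-\ii h}=\log\frac{1-w}{1-w\overline\xi}.
\end{align*}
Comparing coefficients, the $f_j$ are orthonormal in $L^2(\dd v/v)$, and
\begin{equation}\label{eqn:drift}
\int_0^\infty f_j(v)e^{\ii vh}\frac{\dd v}{v}=\frac{\overline\xi^j-1}{\sqrt j}.
\end{equation}
Let $\chi_n\geq0$ be continuous, compactly supported in $(0,\infty)$ and increasing to $1$. Write $W_{j,n}=W_{\delta,x}(f_j\chi_n)$.

We have $W_{\delta,x}(f)=W_{\delta,\omega}(f(v)e^{\ii vh})$. For each fixed $h$, apply Lemma \ref{lem:noise} to the finite complex linear combinations of the functions $f_j\chi_ne^{\ii vh}$, and then integrate over $h$ by dominated convergence. This shows that
$$
\left(\varsigma,\ \xi,\ \nu_\delta,\ (W_{j,n})_{j,n}\right)
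$$
is tight, and that any subsequential limit $(\varsigma,\xi,\nu,W)$ has the following properties. The pair $(\xi,W)$ is independent of $\varsigma$. Given $\xi=\xi(h)$, the $W_{j,n}$ are jointly complex Gaussian, with means $\gamma\int f_j\chi_ne^{\ii vh}\dd v/v$ and covariances $\int f_j\chi_nf_{j'}\chi_{n'}\dd v/v$.

The limits $N_j=\gamma/\sqrt j+\lim_nW_{j,n}$ therefore exist in $L^2$. By (\ref{eqn:drift}), the variables $N_j-\gamma\overline\xi^j/\sqrt j$ are independent standard complex Gaussians, independent of $\xi$. With $\Phi(w)=\sum_jN_jw^j/\sqrt j$, the pair $(\Phi,\xi)$ has law $\QQ$ and is independent of $\varsigma$.

It remains to identify $\nu$. For finite $T$, both $\nu_\delta$ and $W$ are functions of $(\theta,x)$. Hence, for bounded continuous $\psi$ and $G$,
$$
\E\left(\psi(\xi)G(W)\right)=\E\left(G(W)\int\psi\,\dd\nu_\delta\right).
$$
This identity passes to the limit, and then extends to bounded measurable $G$. As $\Phi$ is a function of $W$, it shows that $\E(\nu\mid\Phi)$ is the conditional law of $\xi$ given $\Phi$. In other words,
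$$
\E(\nu\mid\Phi)=\widehat M.
$$
Since $A_w$ and $B_w$ are linear in the measure, expanding the square gives
$$
\E\left(B_w(\nu)\left|\frac{A_w(\nu)}{B_w(\nu)}-\frac{A_w(\widehat M)}{B_w(\widehat M)}\right|^2\right)=\E J_w(\nu)-\E J_w(\widehat M).
$$
By Lemmas \ref{lem:fisher} and \ref{lem:J}, the right side is at most $\gamma^2-\gamma^2=0$. So, almost surely, the real functions $\log B_w(\nu)$ and $\log B_w(\widehat M)$ have the same gradient on a countable dense subset of the disc, hence everywhere. Both vanish at $w=0$, and a measure is determined by its Poisson integral. Therefore $\nu=\widehat M$, which is independent of $\varsigma$. This proves (\ref{eqn:goal}). \qed

\section{The criterion for $\zeta$}\label{sec:zeta}

\subsection{The mollified second moment}

Define $R$ by
$$
\log|\zeta(1/2+\ii t)|=\Re P_0(t)+\Re P(t)+R(t).
$$
To control $R$, we use the following formula, where $c_0$ is Euler's constant.

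\begin{thm}[Balasubramanian, Conrey, Heath-Brown \cite{BCH}]\label{thm:BCH}
Let $a_n\ll_\epsilon n^\epsilon$ be supported on $n\leq T^{1/3}$. Then
\begin{multline*}
\frac1T\int_0^T\Big|\zeta\left(\tfrac12+\ii t\right)\sum_na_nn^{-1/2-\ii t}\Big|^2\dd t\\
=\sum_{n,k}\frac{a_n\overline{a_k}}{[n,k]}\left(\log\frac{T(n,k)^2}{2\pi nk}+2c_0-1\right)+o(1).
\end{multline*}
\end{thm}

\begin{lem}\label{lem:twisted}
For fixed $a\in\RR$ and $0\leq b\leq1$,
$$
\int_\cG e^{2bR+2a\Re P}\dd\lambda\leq e^{a^2\ell+o(L)}.
$$
\end{lem}

\begin{proof}
The case $b=0$ follows from Lemma \ref{lem:transfer}. As $e^{2bR}\leq1+e^{2R}$, we may take $b=1$. The integrand is then $|\zeta e^V|^2$, with $V=-P_0-(1-a)P$. On $\cG$ we have $|V|\ll L^2$, so $|e^V|\leq2|\cE(V)|$ by (\ref{eqn:taylor}).

Write $\cE(V)=\sum_na_nn^{-1/2-\ii t}$. This sum has length $T^{o(1)}$, and $|a_n|\leq\prod_{p^j\|n}(1+|a|)^j/j!\ll_\epsilon n^\epsilon$. Theorem \ref{thm:BCH} on $[0,2T]$ bounds our integral by $O(|D(0)|\log T+|D'(0)|+1)$, where
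$$
D(s)=\sum_{n,k}\frac{a_n\overline{a_k}}{[n,k]}\left(\frac{(n,k)^2}{nk}\right)^s=\E_U\left(|\cE(V)|^2K_s\right),
$$
$$
K_s=\prod_{p\leq X}\sum_{j\in\ZZ}\frac{U_p^j}{p^{|j|(1/2+s)}}=\prod_{p\leq X}\frac{1-p^{-1-2s}}{(1-p^{-1/2-s}U_p)(1-p^{-1/2-s}\overline{U_p})}.
$$
Let $|s|\leq1/\log X$. The logarithm of the modulus of the factor at $p$ is
$$
2\Re(p^{-1/2-s})\Re U_p+\Re(p^{-1-2s})\left(\Re(U_p^2)-1\right)+O(p^{-3/2}).
$$
In particular $\E_U|K_s|^2=e^{O(L)}$, and (\ref{eqn:L4}) gives $|D(s)|\leq\E_U(|e^V|^2|K_s|)+O(e^{-L^2})$. Put $d_p=1$ for $p\leq Y$ and $d_p=1-a$ otherwise. Then
$$
\E_U\left(|e^V|^2|K_s|\right)=\prod_{p\leq X}\left(1+\frac{(\Re p^{-s}-d_p)^2-\Re p^{-2s}}{p}+O(p^{-3/2})\right)\leq\frac{e^{a^2\ell+O(\log L)}}{\log X},
$$
because $p^{-s}=1+O(\log p/\log X)$. Cauchy's estimate yields $|D'(0)|\leq e^{a^2\ell+O(\log L)}$. Since $\log T/\log X=L^4$, the lemma follows.
\end{proof}

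We can now restate the criterion in terms of the measure
$$
\sigma=e^{2\gamma(R+\Re P)-\gamma^2\ell}\,\mathbf 1_\cG\,\lambda=|\zeta|^{2\gamma}e^{-2\gamma\Re P_0-\gamma^2\ell}\,\mathbf 1_\cG\,\lambda.
$$

\begin{lem}\label{lem:sigma}
If $\mu\leq e^{o(L)}\sigma$ on a subset of $\cG$ whose $\mu$-measure tends to $1$, then (\ref{eqn:H}) holds.
\end{lem}

\begin{proof}
Fix $\epsilon>0$. Markov's inequality and Lemma \ref{lem:twisted}, with $(a,b)=(\gamma,1)$ and $(\gamma\pm\epsilon,\gamma)$, give
$$
\sigma(R>\epsilon\ell)\leq e^{-2(1-\gamma)\epsilon\ell+o(L)},\qquad
\sigma(|\Re P-\gamma\ell|>\epsilon\ell)\leq e^{-\epsilon^2\ell+o(L)}.
$$
So both sets have $\mu$-measure $o(1)$. Outside them, $\Re P\geq(\gamma-\epsilon)\ell$ and $\dd\sigma/\dd\lambda\leq e^{(\gamma^2+4\epsilon)\ell}$. As $\epsilon$ is arbitrary, this proves (\ref{eqn:H}).
\end{proof}

The set $\cG^c$ is harmless: by H\"older's inequality and $\int|\zeta|^2\dd\lambda\ll\log T$,
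\begin{equation}\label{eqn:bad}
\int_{\cG^c}|\zeta|^{2\gamma}\dd\lambda\ll\lambda(\cG^c)^{1-\gamma}\log T\ll e^{-L^2}.
\end{equation}

\subsection{Proof of Theorem \ref{thm:main}}

Here $\ell=L$ and $P_0$ is bounded. Heap and Soundararajan \cite{HS} proved that
$$
I_\gamma=\int|\zeta|^{2\gamma}\dd\lambda\gg e^{\gamma^2L}.
$$
Hence $\mu\leq C\sigma$ on $\cG$ for some constant $C$, and $\mu(\cG^c)\to0$ by (\ref{eqn:bad}). Lemma \ref{lem:sigma} and Proposition \ref{prop:criterion} conclude the proof. \qed

\subsection{Proof of Theorem \ref{thm:variants} for the high points}

Let $S$ be the set in (a). Take $\gamma<\gamma'<1$, and let $\mu'$ be the probability measure proportional to $|\zeta|^{2\gamma'}\lambda$. Lemma \ref{lem:twisted} and (\ref{eqn:bad}) give $I_\gamma\leq e^{\gamma^2L+o(L)}$, so
$$
\mu'(S^c)\leq e^{2\gamma(\gamma'-\gamma)L}I_\gamma/I_{\gamma'}\leq e^{-(\gamma'-\gamma)^2L+o(L)}.
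$$
By the previous paragraph, $\mu'\leq e^{\gamma'^2L+o(L)}\lambda$ on a set of $\mu'$-measure $1-o(1)$. Letting $\gamma'\downarrow\gamma$, we obtain $\lambda(S)\geq e^{-\gamma^2L-o(L)}$. It follows that $\mu(\cG^c)\to0$ and that, on $\cG$,
$$
\mu=\frac{\mathbf 1_S}{\lambda(S)}\,\lambda\leq|\zeta|^{2\gamma}e^{-\gamma^2L+o(L)}\lambda\leq e^{o(L)}\sigma.
$$
We conclude as before. \qed

\subsection{Proof of Theorem \ref{thm:variants} for typical intervals}

On each interval $I$ of the partition, $\dd\mu/\dd\lambda=|\zeta|^{2\gamma}/Z_I$, where $Z_I$ is the mean of $|\zeta|^{2\gamma}$ over $I$. Apply (\ref{eqn:AOR}) with $\theta=\kappa+\epsilon$, for a small fixed $\epsilon>0$. For all but a proportion $o(1)$ of the intervals, the middle half of $I$ contains a point $\tau$ satisfying this estimate, and then $Z_I\geq e^{\gamma^2\ell-3\epsilon L}$. Hence $Z_I\geq e^{\gamma^2\ell-o(L)}$ for a proportion $1-o(1)$ of the intervals.

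Next,
$$
\sup_I|P_0|\leq\frac1{|I|}\int_I|P_0|\,\dd t+\int_I|P_0'|\,\dd t.
$$
By the mean value theorem, the right side averaged over $I$ is $O(\sqrt L+|I|\log Y)=O(\sqrt L)$. So $\sup_I|P_0|\leq L^{3/4}$ for a proportion $1-o(1)$ of the intervals.

All intervals have the same $\mu$-measure, so those with both properties carry mass $1-o(1)$. By (\ref{eqn:bad}), their intersection with $\cG^c$ carries mass $o(1)$. On their intersection with $\cG$ we have $\mu\leq e^{o(L)}\sigma$. Lemma \ref{lem:sigma} and Proposition \ref{prop:criterion} give (\ref{eqn:main}). \qed

\end{document}
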